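\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}

\newcommand{\Z}{{\mathbb{Z}}}
\newcommand{\F}{{\mathbb{F}}}
\newcommand{\T}{{\mathbb{T}}}
\newcommand{\HH}{{\mathcal{H}}}
\newcommand{\SL}{\operatorname{SL}}

\numberwithin{equation}{section}

\begin{document}

\title{Exact Kazhdan constants of $\SL_n(\Z)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the Kazhdan constant $\kappa_n$ of $\SL_n(\Z)$ with respect to
the elementary matrices, for every $n\geq 300$. It is given by
\begin{equation*}
\kappa_n=\sqrt{\frac{\mu_n}{n(n-1)}}\, ,
\end{equation*}
where $\mu_n=2n-6+O(1/n)$ is the least nonzero eigenvalue of an explicit
tridiagonal $n\times n$ matrix. Exactly one irreducible representation is
extremal, and it comes from the action on $\F_2^n$. This settles in large
rank a problem going back to Serre, de la Harpe and Valette. For the same
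$n$ and every $q\geq 2$, we also show that the random walk by row
operations on $\SL_n(\Z/q\Z)$ has the same spectral gap as the walk of a
single column.
\end{abstract}

\maketitle

\section{Introduction and Statement of Results}

The elementary matrix $e_{ij}$, $i\neq j$, is obtained from the
$n\times n$ identity matrix by placing $1$ in position $(i,j)$. The set
$S=\{e_{ij}^{\pm1}\}$ generates $G=\SL_n(\Z)$, and its Kazhdan constant is
\begin{equation*}
\kappa_n=\inf_{\pi}\ \inf_{\|\xi\|=1}\ \max_{s\in S}\|\pi(s)\xi-\xi\| ,
\end{equation*}
where $\pi$ runs over the unitary representations of $G$ without nonzero
invariant vectors. Property (T) says that $\kappa_n>0$ for $n\geq 3$ (see
\cite{BHV}). We denote by $\lambda_n$ the infimum, over the same
representations, of the spectrum of the Laplacian
\begin{equation*}
\Delta=\sum_{s\in S}(1-s)=\sum_{i\neq j}X_{ij},\qquad
X_{ij}=(1-e_{ij})^*(1-e_{ij}).
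\end{equation*}
Since a maximum dominates an average,
\begin{equation}\label{I1}
\kappa_n^2\geq \frac{\lambda_n}{n(n-1)}\, .
\end{equation}

The problem of computing $\kappa_n$ goes back to J.-P. Serre and to
P. de la Harpe and A. Valette (see \cite{HV}, \cite{Bu}, \cite{Sh1}). Exact
Kazhdan constants are known for some infinite groups, notably the
$\widetilde A_2$-groups of \cite{CMS}, but the literature on $\SL_n(\Z)$
provides only estimates. After partial results of M. Burger (\cite{Bu}),
an explicit lower bound was found by Y. Shalom (\cite{Sh1}), and one of the
right order $n^{-1/2}$ by M. Kassabov (\cite{Ka}). The sum of squares
criterion of N. Ozawa (\cite{O1}) then led to much better bounds with the
help of computers (\cite{NT}, \cite{KN}, \cite{KKN}). The best published
estimates that we know for large $n$ are
\begin{equation}\label{I2}
\sqrt{\frac{n-2}{2n(n-1)}}\leq\kappa_n\leq\sqrt{\frac 2n}\qquad n\geq 6 .
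\end{equation}
The lower one comes from the inequality $\lambda_n\geq (n-2)/2$ of
M. Kaluba, D. Kielak and P. Nowak (\cite{KKN}). The upper one is due to
A. \.Zuk (see \cite{Sh1}) and uses the representation on
$\ell^2(\Z^n\setminus\{0\})$.

Our purpose is to find the exact value. Let $\pi_2$ be the representation
of $G$ on the functions on $\F_2^n\setminus\{0\}$ with sum zero. On the
functions of the Hamming weight $k\in\{1,\dots,n\}$, the Laplacian acts as
the tridiagonal matrix
\begin{equation}\label{I3}
(J_nf)(k)=2k\big((n-1)f(k)-(n-k)f(k+1)-(k-1)f(k-1)\big).
\end{equation}
Let $\mu_n$ be the least nonzero eigenvalue of $J_n$. The main result of
the paper, Theorem \ref{T5.1}, states that
\begin{equation}\label{I4}
\lambda_n=\mu_n,\qquad \kappa_n=\sqrt{\frac{\mu_n}{n(n-1)}}
\qquad n\geq 300 .
\end{equation}
In particular $\kappa_n$ is an algebraic number. In the same range we prove
\begin{equation}\label{I5}
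2n-6-\frac{20}{n}\leq\mu_n<2n-6-\frac{16}{n}\, ,
\end{equation}
while every unitary representation $\pi$ that contains neither the trivial
representation nor $\pi_2$ satisfies
\begin{equation}\label{I6}
\pi(\Delta)\geq 2n-6-\frac{16}{n}\, .
\end{equation}
Thus $\pi_2$ is the only extremal irreducible representation.

The method also applies to each congruence quotient. Let $\Omega_q$ be the
set of first columns of the matrices in $\SL_n(\Z/q\Z)$. Let $\lambda_n(q)$
and $\omega_n(q)$ be the least nonzero eigenvalues of $\Delta$ on
$\ell^2(\SL_n(\Z/q\Z))$ and on $\ell^2(\Omega_q)$. Theorem \ref{T5.2}
states that
\begin{equation}\label{I7}
\lambda_n(q)=\omega_n(q)\qquad n\geq 300,\quad q\geq 2 .
\end{equation}
This is an analogue, for uniformly chosen row operations, of Aldous'
spectral gap conjecture on transpositions, proved in \cite{CLR}. The walk
on $\Omega_q$ was studied in \cite{DS}.

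Section 2 is inspired by the norm estimates of F. Boca and A. Zaharescu for
almost Mathieu operators (\cite{BZ}). By squaring the eigenvalue equation
and completing squares, they obtain two bounds in which the same unknown
quantity occurs with opposite signs, and they then eliminate this quantity.
A similar elimination occurs twice in our proof.

In Section 2 the unknown quantity is a sum of Harper operators, and its
elimination gives
\begin{equation}\label{I8}
\lambda_n\geq\frac{5n-46}{4}\, .
\end{equation}
This already improves the lower bound in \eqref{I2} for $n\geq 15$, and
needs no computer. The link between \cite{BZ} and $\Delta^2$ was discovered
by Ozawa (\cite{O2}). We follow his reduction to Heisenberg groups, which
rests on the decomposition of $\Delta^2$ in \cite{KKN}.

In Sections 3 and 4 the unknown quantity is the total mass $\ell$ that an
eigenvector puts on the fixed spaces of the $n$ standard copies of
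$\SL_{n-1}(\Z)$. When $\ell$ is small, the eigenvalue is bounded below by
an induction of the type introduced for Kac's walk by E. Carlen,
M. Carvalho and M. Loss (\cite{CCL}). When $\ell$ is large, it is bounded
below by the squared eigenvalue equation. The required angle estimates use
Burger's spectral measures and Shalom's bounded generation argument
(\cite{Sh1}, \cite{Sh2}). Similar orthogonality relations appear, in the
limit $n\to\infty$, in the proofs of property (T) by M. Nitsche and by
R. Sauer and E. Schesler (see \cite{SS}). Section 5 supplies the test
vectors.

We do not determine $\kappa_n$ for $3\leq n<300$, and the threshold $300$
has not been optimized. Some restriction is necessary, because
$\mu_3=12-4\sqrt2$, whereas \.Zuk's example and \eqref{I1} give
$\lambda_3\leq 4$.

\section{A proof of the inequality $\lambda_n\geq(5n-46)/4$}

Let $x_k,y_k$, $1\leq k\leq r$, and $z$ be unitaries such that
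$x_ky_k=zy_kx_k$, and such that all other pairs commute. We denote
\begin{equation*}
\begin{split}
&p_k=1-x_k,\qquad q_k=1-y_k,\qquad X_k=p_k^*p_k,\qquad Y_k=q_k^*q_k,\\
&Z=(1-z)^*(1-z),\qquad O=\sum_{k\neq l}X_kY_l,\qquad
H=\sum_k(x_k+x_k^*+y_k+y_k^*).
\end{split}
\end{equation*}
When $z=e^{2\pi i\theta}$, the last operator is a sum of $r$ commuting
Harper operators. For any operator $T$ we put
\begin{equation*}
Q(T)=\tfrac12(T^*T+TT^*)=(\operatorname{Re}T)^2+(\operatorname{Im}T)^2 .
\end{equation*}
The parallelogram law gives $Q(T)+Q(T')\geq\frac12Q(T-T')$.

The products $M_k=p_kq_k$ and $M_k'=q_kp_k$ satisfy
\begin{equation}\label{2.1}
M_k-M_k'=(z-1)y_kx_k,\qquad M_k-zM_k'=(1-z)(1-x_k-y_k).
\end{equation}
Since $y_k^*x_ky_k+y_kx_ky_k^*=(2-Z)x_k$, we have
\begin{equation*}
\begin{split}
q_k^*X_kq_k+q_kX_kq_k^*
&=X_kY_k+Y_kX_k+y_k^*X_ky_k+y_kX_ky_k^*-2X_k\\
&=X_kY_k+Y_kX_k+Z(x_k+x_k^*).
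\end{split}
\end{equation*}
The same holds with $x_k$ and $y_k$ interchanged. The average of the two
identities, which also appears in \cite{O2}, yields
\begin{equation}\label{2.2}
D:=\sum_k\big(Q(M_k)+Q(M_k')\big)=\sum_k(X_kY_k+Y_kX_k)+\tfrac12ZH .
\end{equation}
The first relation in \eqref{2.1} shows that
\begin{equation}\label{2.3}
D\geq \frac r2\, Z .
\end{equation}

For $k\neq l$ we have $M_k^*M_l=(p_l^*q_k)^*(p_k^*q_l)$. Expanding the
Hermitian square of $p_l^*q_k-p_k^*q_l$, we find
\begin{equation*}
M_k^*M_l+M_l^*M_k\leq X_kY_l+X_lY_k .
\end{equation*}
As $M_k^*$ commutes with $M_l$, the sum $M=\sum_kM_k$ satisfies
$Q(M)\leq O+\sum_kQ(M_k)$. The analogous inequality holds for
$M'=\sum_kM_k'$. Hence, by the second relation in \eqref{2.1},
\begin{equation}\label{2.4}
2O+D\geq Q(M)+Q(zM')\geq\tfrac12Q(M-zM')\geq\tfrac18Z(H-2r)^2 .
\end{equation}

\medskip

\begin{lem}\label{L2.1}
For every $r\geq1$, we have
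\begin{equation*}
O+\sum_k(X_kY_k+Y_kX_k)+Z\sum_k(X_k+Y_k)\geq\Big(\frac{5r}{4}-9\Big)Z .
\end{equation*}
\end{lem}

{\sl Proof.}
By \eqref{2.2}, the left-hand side equals
\begin{equation*}
\big(O+\tfrac12D\big)+\tfrac12D+Z\big(r-\tfrac32(H-2r)\big).
\end{equation*}
A large value of $H$ is harmful in the last term, but it is helpful in
\eqref{2.4}. By \eqref{2.3} and \eqref{2.4}, the expression is at least
\begin{equation*}
Z\bigg(\frac{5r}{4}-9+\Big(\frac{H-2r}{4}-3\Big)^2\bigg).
\end{equation*}
\qed

\medskip

\begin{thm}\label{T2.2}
For every $n\geq3$, the inequality $\Delta^2\geq\frac14(5n-46)\Delta$ holds
in all unitary representations of $G$. In particular \eqref{I8} holds, and
$\lambda_{42}\geq41$.
\end{thm}

{\sl Proof.}
Apply Lemma \ref{L2.1} with $r=n-2$ to $z=e_{ij}$, $x_k=e_{ik}$ and
$y_k=e_{kj}$, where $k\neq i,j$, and sum over all $i\neq j$. On the left,
each ordered product $X_{ab}X_{cd}$ with $\{a,b\}\neq\{c,d\}$ occurs exactly
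once. It comes from the first term if the four indices are distinct, from
the second if $b=c$ or $a=d$, and from the third if $a=c$ or $b=d$. The rest
of $\Delta^2$ is $\sum_{i<j}(X_{ij}+X_{ji})^2\geq0$. This proves the first
assertion. The others follow since the kernel of $\Delta$ consists of the
invariant vectors.
\qed

\bigskip

\section{Angle estimates for vectors fixed by $\SL_{n-1}(\Z)$}

From now on $n\geq43$ and $N=n-1$. We consider a unitary representation of
$G$ on $\HH$ without nonzero invariant vectors, and write $gv$ for the
action. The fixed space of a subgroup $L$ is denoted by $\HH^L$, and the
projection onto it by $P_L$. The standard basis of $\Z^n$ is
$(\epsilon_i)$.

Let $K_i\cong\SL_N(\Z)$ be generated by the $e_{jk}$ with $j,k\neq i$. Let
$R_i$ and $C_i$ be the free abelian groups with bases $(e_{ij})_{j\neq i}$
and $(e_{ji})_{j\neq i}$, and $C_i^m$ the one with basis
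$(e_{ji}^m)_{j\neq i}$. These groups are normalized by $K_i$, so their
projections commute with $P_{K_i}$. The stabilizer of $\epsilon_i$ is
$R_iK_i$. We set
\begin{equation*}
V_i=\HH^{R_iK_i},\qquad V_i'=\HH^{C_iK_i},\qquad
A_i=\HH^{K_i}\cap(V_i+V_i')^\perp .
\end{equation*}
Note that $P_{R_i}$ and $P_{C_i}$ vanish on $A_i$.

Put $\Gamma_m=\{g\in G:g\epsilon_1\equiv\epsilon_1\pmod m\}$, so that
$\Gamma_1=G$. The action of $G$ on $G/\Gamma_2=\F_2^n\setminus\{0\}$ is
doubly transitive. Hence $\pi_2$ is irreducible, and $\HH^{\Gamma_2}=0$ if
and only if $\HH$ does not contain $\pi_2$. We realize $\pi_2$ on
\begin{equation*}
\{f\in\ell^2(\F_2^n):f(0)=\widehat f(0)=0\},\qquad
\widehat f(u)=2^{-n/2}\sum_x(-1)^{u\cdot x}f(x).
\end{equation*}
The automorphism $\tau(g)=(g^t)^{-1}$ fixes $\Delta$ and interchanges $R_i$
and $C_i$. The Fourier transform intertwines $\pi_2$ with $\pi_2\circ\tau$,
and so it commutes with $\Delta$.

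We need the following classical fact (\cite[Proposition 9]{Bu}). For
$N\geq2$, an ergodic $\SL_N(\Z)$-invariant probability measure on $\T^N$ is
either the Haar measure or the uniform measure on a finite orbit. The finite
orbits are the sets of points of a given exact order.

\medskip

\begin{lem}\label{L3.1}
Let $L$ be one of $R_i,C_i,C_i^2$, and let $v\in\HH^{K_i}$ satisfy $P_Lv=0$.

{\em (i)} If $L'$ is generated by $d\geq1$ elements of the basis of $L$,
then $\|P_{L'}v\|\leq2^{-d/2}\|v\|$.

{\em (ii)} If $c$ belongs to the basis of $L$, then
$\|P_{K_i}cv\|\leq2^{2-n}\|v\|$.
\end{lem}

{\sl Proof.}
Take $\|v\|=1$. The spectral measure $\nu$ of $v$ on $\widehat L=\T^N$ is
$\SL_N(\Z)$-invariant and has no atom at $0$. It is therefore a mixture of
the Haar measure and of the uniform measures $\nu_m$ on the points of order
$m\geq2$. The Haar measure contributes nothing to the two quantities below.

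(i) The number $\|P_{L'}v\|^2$ is the $\nu$-probability that $d$ given
coordinates vanish. If $a/m$ has law $\nu_m$ and $p$ is a prime factor of
$m$, then $a$ modulo $p$ is uniform on $\F_p^N\setminus\{0\}$. So this
probability is at most $(p^{N-d}-1)/(p^N-1)\leq2^{-d}$.

(ii) There are at least $2^N-1$ points of order $m$. By M\"obius inversion,
the sum of a coordinate character over them is $0$ or $\pm1$. Thus
$|\langle cv,v\rangle|\leq2^{2-n}$. The operator $P_{K_i}cP_{K_i}$ commutes
with $P_L$. It is self-adjoint, because a diagonal matrix in $K_i$
conjugates $c$ to $c^{-1}$. Hence its norm on $\ker P_L$ is at most
$2^{2-n}$.
\qed

\medskip

\begin{lem}\label{L3.2}
Let $m\in\{1,2\}$ and suppose that $\HH^{\Gamma_m}=0$. For every unit vector
$v\in V_i$ and every $j\neq i$, we have
\begin{equation*}
\|P_{K_i}e_{ji}^mv\|\leq9\cdot2^{-n/2},\qquad
\|P_{C_i^m}v\|\leq10\cdot2^{-n/2}.
\end{equation*}
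\end{lem}

{\sl Proof.}
After a conjugation we may take $i=1$ and $j=2$. We first check that
\begin{equation}\label{3.1}
\Gamma_m=C_1^mR_1C_1^mR_1K_1 .
\end{equation}
Let $g\in\Gamma_m$ and write $g\epsilon_1=(a,mu)$, with $u\in\Z^N$. Since
$\Z$ has stable rank $2$, there is $x\in\Z^N$ such that $u'=u+ax$ is
primitive. An element of $C_1^m$ takes $(a,mu)$ to $(a,mu')$. As
$a\equiv1\pmod m$, an element of $R_1$ takes this vector to $(1,mu')$. An
element of $C_1^m$ takes the latter to $\epsilon_1$, and \eqref{3.1}
follows.

Set $w=P_{K_1}e_{21}^mv$ and $v'=P_{C_1^m}v$. Lemma \ref{L3.1}(ii), applied
to $v-v'$, gives
\begin{equation}\label{3.2}
\|w-v'\|\leq2^{2-n}.
\end{equation}
The vector $e_{21}^mv$ is fixed by the stabilizer of
$\epsilon_1+m\epsilon_2$, hence by $L'=\langle e_{1k}:k\geq3\rangle$. For
$w'=w-P_{R_1}w$, Lemma \ref{L3.1}(i) gives
\begin{equation*}
\|w'\|^2=\langle e_{21}^mv,w'\rangle=\langle e_{21}^mv,P_{L'}w'\rangle
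\leq2\cdot2^{-n/2}\|w'\| .
\end{equation*}
Thus $R_1$ moves $w$ by at most $4\cdot2^{-n/2}$, and $C_1^m$ moves it by
at most $2^{3-n}$. By \eqref{3.1}, the orbit $\Gamma_mw$ lies within
$9\cdot2^{-n/2}$ of $w$. The vector of least norm in its closed convex hull
is fixed by $\Gamma_m$, so it is $0$. Therefore $\|w\|\leq9\cdot2^{-n/2}$,
and the second bound follows from \eqref{3.2}.
\qed

\medskip

We attach a label, which is a pair of sets of indices, to each of the
following spaces:
\begin{equation*}
\begin{array}{ll@{\qquad\quad}ll}
V_i & (\{i\},\emptyset) & e_{ji}^{\pm1}V_i & (\{i,j\},\emptyset)\\[2pt]
V_i' & (\emptyset,\{i\}) & e_{ij}^{\pm1}V_i' & (\emptyset,\{i,j\})\\[2pt]
A_i & (\{i\},\{i\}) & e_{ji}^{\pm1}A_i & (\{i,j\},\{i\})\\[2pt]
 & & e_{ij}^{\pm1}A_i & (\{i\},\{i,j\}).
\end{array}
\end{equation*}
The space $e_{ji}^{\pm1}V_i$ is the fixed space of the stabilizer of
$\epsilon_i\pm\epsilon_j$. Using also $\tau$, we get
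\begin{equation}\label{3.3}
e_{ji}^{\pm1}V_i=e_{ij}^{\pm1}V_j,\qquad
e_{ij}^{\pm1}V_i'=e_{ji}^{\pm1}V_j' .
\end{equation}
Put $\gamma=11\cdot2^{-n/2}$. Two spaces are called $\gamma$-orthogonal if
$|\langle w,w'\rangle|\leq\gamma$ for all unit vectors $w$ in the first and
$w'$ in the second.

\medskip

\begin{lem}\label{L3.3}
{\em (i)} Spaces with different labels are $\gamma$-orthogonal.

{\em (ii)} If $\HH$ does not contain $\pi_2$, then $e_{ji}V_i$ and
$e_{ji}^{-1}V_i$ are $\gamma$-orthogonal, and so are $e_{ij}V_i'$ and
$e_{ij}^{-1}V_i'$.
\end{lem}

{\sl Proof.}
(i) Let the labels be $(I,J)$ and $(I',J')$. Applying $\tau$ and exchanging
the spaces if necessary, we may assume that there is $k\in I\setminus I'$.
Choose a set $T$ of four indices that contains $I,J,I',J'$, and put
$L=\langle e_{lk}:l\notin T\rangle$.

A unit vector in either space has the form $sv$. Here $v$ lies in $V_i$,
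$V_i'$ or $A_i$ for some $i\in T$, and $s=(s_{ab})$ is the identity or a
generator with indices in $T$. For $l\notin T$ we have
$s^{-1}e_{lk}s=\prod_{b\in T}e_{lb}^{s_{kb}}$. The $e_{lb}$ with
$l\notin T$ and $b\in T$ commute, and those with $b\neq i$ fix $v$. Hence,
for all integers $a_l$,
\begin{equation}\label{3.4}
\Big(\prod_{l\notin T}e_{lk}^{a_l}\Big)sv
=s\Big(\prod_{l\notin T}e_{li}^{a_ls_{ki}}\Big)v .
\end{equation}

For the second space, $k\notin I'$ means that $s_{ki}=0$ or $v\in V_i'$. So
this space is fixed by $L$. For the first space, $s_{ki}=\pm1$ and $v$ lies
in $V_i$ or $A_i$. With $L'=\langle e_{li}:l\notin T\rangle$, we infer from
\eqref{3.4}, Lemma \ref{L3.2} with $m=1$, and Lemma \ref{L3.1}(i) that
\begin{equation*}
\begin{split}
\|P_Lsv\|^2=\|P_{L'}v\|^2&=\|P_{C_i}v\|^2+\|P_{L'}(v-P_{C_i}v)\|^2\\
&\leq(100+16)2^{-n}\leq\gamma^2 .
\end{split}
\end{equation*}

(ii) For $v,v'\in V_i$ we have
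$\langle e_{ji}v,e_{ji}^{-1}v'\rangle=\langle P_{K_i}e_{ji}^2v,v'\rangle$,
and Lemma \ref{L3.2} applies with $m=2$. The assertion on $V_i'$ follows by
applying $\tau$, since $\pi_2\circ\tau\cong\pi_2$.
\qed

\bigskip

\section{Improved lower bound estimates in the range $n\geq43$}

Let $\xi\in\HH$ be a unit vector with $\Delta\xi=E\xi$. We say that $\xi$
is
\begin{itemize}
\item[] of type I if $\HH$ does not contain $\pi_2$;
\item[] of type II if the representation is $\pi_2$ and $\xi$ changes sign
under some transposition of coordinates;
\item[] of type III if the representation is $\pi_2$ and $\xi$ is a
symmetric function.
\end{itemize}
It suffices to consider these three types. Indeed, a representation without
invariant vectors is the sum of a multiple of $\pi_2$ and of a
representation without $\Gamma_2$-fixed vectors. The bottom of the spectrum
of the latter is an eigenvalue in an ultrapower. This ultrapower has no
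$\Gamma_2$-fixed vectors either, since $\Gamma_2$ has property (T). In
$\pi_2$, each eigenspace is stable under permutations of coordinates, so it
contains a vector of type II or III.

We set
\begin{equation*}
\ell=\sum_i\|P_{K_i}\xi\|^2,\qquad \delta=2N-E,\qquad
\eta=50n^22^{-n/2}.
\end{equation*}
The Laplacian of $K_i$ is at least $\lambda_{n-1}(1-P_{K_i})$, and the sum
of these $n$ Laplacians is $(n-2)\Delta$. This gives our first estimate
\begin{equation}\label{4.1}
E\geq\frac{\lambda_{n-1}}{n-2}\,(n-\ell).
\end{equation}
In the second estimate, $\ell$ acts in the opposite direction.

\medskip

\begin{lem}\label{L4.1}
If $\delta\geq0$, then
\begin{equation}\label{4.2}
\ell\Big(1+\frac{\delta^2}{\sigma N}\Big)\leq1+\eta
\end{equation}
holds with $\sigma=8$. It holds with $\sigma=4$ if $\xi$ is of type
{\em I} or {\em II}.
\end{lem}

{\sl Proof.}
Let $P_U$ be the projection onto a subspace $U$, and put $F(U)=\|P_U\xi\|$.
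A family of at most $4n^2$ pairwise $\gamma$-orthogonal spaces satisfies the
Bessel inequality
\begin{equation}\label{4.3}
\sum_UF(U)^2\leq1+4n^2\gamma ,
\end{equation}
because the right-hand side bounds the norm of any Gram matrix of unit
vectors taken one from each space.

Let now $U$ run over the $3n$ spaces $V_i,V_i',A_i$, and put
$\ell_0=\sum_UF(U)^2$. Since $V_i$ and $V_i'$ are $\gamma$-orthogonal,
$\ell_0\geq(1-\gamma)\ell$. Let $S_U\subset S$ be the set of generators
applied to $U$ in the list of Section 3. It is symmetric, and has $2N$
elements for $V_i$ and $V_i'$, and $4N$ elements for $A_i$. The other
generators fix $U$ pointwise. So the eigenvalue equation gives
\begin{equation*}
(|S_U|-E)P_U\xi=\sum_{s\in S_U}P_Us^{-1}\xi .
\end{equation*}
We square this and use Cauchy--Schwarz, to get
\begin{equation}\label{4.4}
\sum_{s\in S_U}F(sU)^2\geq\frac{(|S_U|-E)^2}{|S_U|}\,F(U)^2
\geq\frac{\delta^2}{2N}\,F(U)^2 .
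\end{equation}
For $U=A_i$, the last step uses $2N+\delta\geq2\delta$. Let $W$ be the sum
of the left-hand sides of \eqref{4.4} over those $U$ with $F(U)\neq0$. Then
$W\geq\delta^2\ell_0/(2N)$. By \eqref{3.3}, each translate of a space $V_i$
or $V_i'$ is counted at most twice in $W$. Each translate of a space $A_i$
is counted at most once.

Fix one of the signs $\pm$. By Lemma \ref{L3.3}(i), we can apply \eqref{4.3}
to the $3n$ spaces $U$ together with their translates with this sign. The
average over the two signs gives
\begin{equation*}
\ell_0+\tfrac14W\leq1+4n^2\gamma .
\end{equation*}
Since $(1+4n^2\gamma)/(1-\gamma)\leq1+\eta$, this proves \eqref{4.2} with
$\sigma=8$. For $\sigma=4$ it is enough to show that
\begin{equation}\label{4.5}
\ell_0+\tfrac12W\leq1+4n^2\gamma .
\end{equation}

For type I, Lemma \ref{L3.3}(ii) allows us to include the translates of
$V_i$ and $V_i'$ with both signs, and to average only over the sign used for
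the $A_i$. Each family has $3n+4n(n-1)\leq4n^2$ members, and \eqref{4.5}
follows.

In $\pi_2$ the two signs give the same space. Moreover $A_i=0$, because
$K_i$ has three orbits on $\F_2^n\setminus\{0\}$. With
$c^2=(2^n-1)/(2^n-2)$ we have
\begin{equation}\label{4.6}
\begin{aligned}
F(V_i)&=c|\xi(\epsilon_i)|,&
F(e_{ji}V_i)&=c|\xi(\epsilon_i+\epsilon_j)|,\\
F(V_i')&=c|\widehat\xi(\epsilon_i)|,&
F(e_{ij}V_i')&=c|\widehat\xi(\epsilon_i+\epsilon_j)| .
\end{aligned}
\end{equation}
Let $\xi$ be of type II, say for the transposition $(1\,2)$. Then $\xi(u)$
and $\widehat\xi(u)$ vanish when $u_1=u_2$. Only $i=1,2$ contribute to $W$,
and the translates with $\{i,j\}=\{1,2\}$ contribute $0$. So each label
accounts for at most two nonzero terms of $W$, and these are equal. Now
\eqref{4.5} follows from \eqref{4.3}.
\qed

\medskip

A vector of type III is a function $f(k)$ of the Hamming weight, with
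$\sum_k\binom nk|f(k)|^2=1$. In terms of $a_k=(n-k)f(k+1)/f(k)$, the equation
$J_nf=Ef$ reads
\begin{equation}\label{4.7}
a_1=\frac\delta2\, ,\qquad
a_k=\frac{(k-1)N}{k}+\frac{\delta}{2k}-\frac{(k-1)(N+2-k)}{a_{k-1}}\, ,
\end{equation}
as long as $f(1),\dots,f(k)$ are nonzero.

\medskip

\begin{lem}\label{L4.2}
Suppose that $\xi$ is of type {\em III}, that $N\geq100$, and that
$0<N/\delta\leq N/4-1.2$. Then $\ell\leq1/4$.
\end{lem}

{\sl Proof.}
We claim that $n|f(1)|^2\leq1/20$, and may assume that $f(1)\neq0$. Since
$\delta>4$, we obtain successively from \eqref{4.7}
\begin{equation*}
\begin{split}
&a_1\geq2,\qquad a_2=\frac N2+\frac\delta4-\frac{2N}{\delta}\geq3.4,\qquad
a_3\geq\frac{2N+2}{3}-\frac{N-1}{1.7}\geq9,\\
&a_4\geq\frac{3N}{4}-\frac N3\geq0.4N,\qquad a_5\geq0.8N-10\geq0.7N,\\
&a_k\geq\frac{5N}{6}-\frac{9}{0.7}\geq0.7N\qquad 6\leq k\leq10 .
\end{split}
\end{equation*}
The claim follows, because
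\begin{equation*}
\frac{\binom n{11}|f(11)|^2}{n|f(1)|^2}
=\prod_{k=1}^{10}\frac{a_k^2}{(k+1)(n-k)}
\geq\frac{(2\cdot3.4\cdot9\cdot0.4\cdot0.7^6)^2N^4}{11!}>20 .
\end{equation*}
The vector $\widehat\xi$ is also of type III, with the same eigenvalue, so
the claim applies to it too. By \eqref{4.6},
$\ell\leq c^2/(10(1-\gamma))\leq1/4$.
\qed

\medskip

The next lemma eliminates $\ell$.

\begin{lem}\label{L4.3}
Let $h>0$, $b\geq1+h$, $t=N/b^2$ and $\sigma\in\{4,8\}$. Suppose that
\begin{equation*}
\lambda_{n-1}\geq(n-2)\Big(2-\frac1{b-h}\Big),\qquad 100\sigma\eta\leq t,
\end{equation*}
and that
\begin{equation}\label{4.8}
h(\sigma+t)\leq0.99\Big(2-\frac{1+2h}{b}\Big).
\end{equation}
Then $E\geq N(2-1/b)$ in each of the following cases:

{\em (i)} $\sigma=8$;

{\em (ii)} $\sigma=4$, and $\xi$ is of type {\em I} or {\em II};

{\em (iii)} $\sigma=4$, $\xi$ is of type {\em III}, $N\geq100$, $t\leq12$
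and $b\leq N/4-1.2$.
\end{lem}

{\sl Proof.}
Assume that $E<N(2-1/b)$, that is, $\delta>N/b$. Put $a=b-h$. By
\eqref{4.1} we have $(2-1/a)(N+1-\ell)<N(2-1/b)$. Together with \eqref{4.8},
this gives
\begin{equation*}
1-\ell<\frac{Nh}{b(2a-1)}=\frac{th}{2-(1+2h)/b}\leq\frac{0.99\,t}{\sigma+t}\, .
\end{equation*}
On the other hand $\ell\leq(1+\eta)\sigma/(\sigma+t)$. This follows from
Lemma \ref{L4.1} in cases (i) and (ii), and from Lemma \ref{L4.2} in case
(iii). Hence
\begin{equation*}
1-\ell\geq\frac{t-\sigma\eta}{\sigma+t}\geq\frac{0.99\,t}{\sigma+t}\, ,
\end{equation*}
a contradiction.
\qed

\medskip

Let $B$ be the continuous piecewise linear function on $[41,\infty)$ defined
by the table below. On the piece that starts at $N_0$, it has initial value
$B(N_0)$ and slope $h$. The last two columns bound the left-hand side of
\eqref{4.8} from above and its right-hand side from below, for $b=B(N_0)$
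and $t=N_0/b^2$.
\begin{equation*}
\begin{array}{r|r|l|c|c|c}
N_0&B(N_0)&h&\sigma&\mbox{left}&\mbox{right}\\ \hline
41&1.00&0.019&8&0.931&0.952\\
51&1.19&0.025&8&1.101&1.106\\
65&1.54&0.036&8&1.275&1.290\\
80&2.08&0.051&8&1.352&1.455\\
100&3.10&0.11&4&1.585&1.590\\
120&5.30&0.2&4&1.655&1.718\\
140&9.30&0.32&4&1.798&1.805\\
160&15.70&0.4&4&1.860&1.866\\
200&31.70&0.455&4&1.911&1.920
\end{array}
\end{equation*}
Since $2hN\geq B(N)$ on every piece, $N/B(N)^2$ is decreasing. Therefore
\eqref{4.8} holds for $b=B(N)$ along the whole of each piece.

\medskip

\begin{thm}\label{T4.4}
For every $n\geq300$, we have $\lambda_n\geq2n-6-20/n$. Moreover,
$E\geq2n-6-16/n$ for every eigenvector of type {\em I} or {\em II}.
\end{thm}

{\sl Proof.}
Put $b_N=\min(B(N),N/4-1.2)$. We show by induction that
\begin{equation}\label{4.9}
\lambda_{N+1}\geq N\Big(2-\frac1{b_N}\Big)\qquad N\geq41 .
\end{equation}
The case $N=41$ is Theorem \ref{T2.2}. For $N\geq42$ we use Lemma
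\ref{L4.3} with $b=b_N$, taking $h$ and $\sigma$ from the piece that
contains $[N-1,N]$. Then $1\leq b_N-h\leq b_{N-1}$.

For $N\leq200$ we have $b_N=B(N)$. For $N>200$ we have $b_N\geq31.7$ and
$t\leq0.2$. So \eqref{4.8} holds in both cases. The condition
$100\sigma\eta\leq t$ follows from the bounds
\begin{equation*}
\begin{array}{lll}
\eta\leq0.032,& t\geq36&\qquad 42\leq N\leq51,\\
\eta\leq0.0015,& t\geq10&\qquad 52\leq N\leq100,\\
\eta\leq1/(400N),& t\geq1/N&\qquad N\geq101 .
\end{array}
\end{equation*}
For $N\leq100$, case (i) of the lemma applies. For $N\geq101$ we have
$t\leq12$, so cases (ii) and (iii) cover all three types. This proves
\eqref{4.9}.

Since $B(298)=76.29$, we have $b_N=N/4-1.2$ for $N\geq298$. For $n\geq300$,
inequality \eqref{4.9} thus gives
\begin{equation*}
\lambda_n\geq2n-6-\frac{19.2}{n-5.8}\geq2n-6-\frac{20}n\, .
\end{equation*}

Finally, take $\sigma=4$, $h=0.47$ and $b=b_{N-1}+h=N/4-0.98$. Then
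$b\geq73$ and $1/N\leq t\leq0.06$. The left-hand side of \eqref{4.8} is less
than $1.91$, and the right-hand side is greater than $1.95$. For types I and
II, case (ii) of the lemma gives
\begin{equation*}
E\geq2n-6-\frac{15.68}{n-4.92}\geq2n-6-\frac{16}n\, .
\end{equation*}
\qed

\bigskip

\section{Some upper bounds for the spectral gap, and its exact value}

In this section $n\geq300$. Let $G$ act transitively on a finite set, and
let $\phi\neq0$ be a function supported on a proportion at most $\rho<1$ of
this set. Subtracting the mean of $\phi$ does not change
$\langle\Delta\phi,\phi\rangle$, and lowers $\|\phi\|^2$ by at most
$\rho\|\phi\|^2$. So the least nonzero eigenvalue of $\Delta$ on this set is
at most
\begin{equation}\label{5.1}
\frac{\langle\Delta\phi,\phi\rangle}{(1-\rho)\|\phi\|^2}\, .
\end{equation}

We first take the set $\F_2^n\setminus\{0\}$, and choose
\begin{equation*}
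\delta=\frac{4N}{N-4}\, ,\qquad E=2N-\delta=2n-6-\frac{16}{n-5}\, .
\end{equation*}
The recursion \eqref{4.7} gives $a_1>0$, $a_2=3+4/(N-4)$, and
\begin{equation*}
a_3=\frac23+\frac\delta6+2(N-1)\Big(\frac13-\frac1{a_2}\Big)\in(0,3),\qquad
a_4<\frac{3N}4+1-(N-2)<0 .
\end{equation*}
Define $f(1)=1$ and $f(k+1)=a_kf(k)/(n-k)$ for $k\leq4$. Then
$f(1),\dots,f(4)$ are positive, $f(5)$ is negative, and $(J_nf)(k)=Ef(k)$
for $k\leq4$. Let $\phi$ equal $f(k)$ on the vectors of weight $k\leq4$, and
$0$ elsewhere. Replacing $f(5)$ by $0$ lowers $(J_nf)(4)$, so
$\langle\Delta\phi,\phi\rangle\leq E\|\phi\|^2$. As $\phi$ is symmetric,
the bound \eqref{5.1} applies to $\mu_n$, and we get
\begin{equation}\label{5.2}
\mu_n\leq\frac{2n-6-16/(n-5)}{1-n^42^{-n}}<2n-6-\frac{16}n\, .
\end{equation}

\medskip

\begin{thm}\label{T5.1}
For every $n\geq300$, we have
\begin{equation*}
\lambda_n=\mu_n,\qquad\kappa_n=\sqrt{\frac{\mu_n}{n(n-1)}}\, ,
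\end{equation*}
and the estimates \eqref{I5} and \eqref{I6} hold. The infimum that defines
$\kappa_n$ is attained in a representation if and only if this
representation contains $\pi_2$.
\end{thm}

{\sl Proof.}
The least eigenvalue of type III is $\mu_n$. By Theorem \ref{T4.4} and
\eqref{5.2}, all eigenvalues of types I and II are at least
$2n-6-16/n>\mu_n$. Hence $\lambda_n=\mu_n$. The same two results give
\eqref{I5} and \eqref{I6}.

Let $\xi$ be a unit eigenvector of type III for $\mu_n$. By symmetry,
$\|s\xi-\xi\|$ does not depend on $s\in S$, so its square is
$\mu_n/(n(n-1))$. Thus equality holds in \eqref{I1}, and it is attained in
$\pi_2$. By \eqref{I6}, it is not attained in a representation that does not
contain $\pi_2$.
\qed

\medskip

We next take the set $\Omega_q$, with $q\geq3$ odd. It has more than $2^n$
elements. Let $\phi$ equal $1$ on the $2n$ vectors $\pm\epsilon_i$, $1/N$ on
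the $2nN$ vectors $\pm\epsilon_i\pm\epsilon_j$, and $0$ elsewhere. On a
vector of the first kind, $\Delta\phi=2N-2$. A vector of the second kind is
moved by $4N$ generators, two of which take it to a vector of the first
kind, so $\Delta\phi\leq2$ there. Hence
$\langle\Delta\phi,\phi\rangle\leq4nN$, while $\|\phi\|^2=2n^2/N$. By
\eqref{5.1},
\begin{equation}\label{5.3}
\omega_n(q)\leq\frac{2n-4+2/n}{1-2n^22^{-n}}<2n-3.98 .
\end{equation}

\medskip

\begin{thm}\label{T5.2}
For every $n\geq300$ and every $q\geq2$, we have
$\lambda_n(q)=\omega_n(q)$.
\end{thm}

{\sl Proof.}
Clearly $\lambda_n\leq\lambda_n(q)\leq\omega_n(q)$. If $q$ is even, then
$\ell^2(\Omega_q)$ contains $\pi_2$, and all three numbers equal $\mu_n$.

Let $q$ be odd. In a representation of $\SL_n(\Z/q\Z)$ without invariant
vectors, every eigenvector is of type I, and \eqref{4.1} holds with
$\lambda_{n-1}(q)$ in place of $\lambda_{n-1}$. Case (iii) of Lemma
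\ref{L4.3} is now never needed. So the induction in Theorem \ref{T4.4} runs
with $B(N)$ in place of $b_N$, and gives
\begin{equation}\label{5.4}
\frac{\lambda_{n-1}(q)}{n-2}\geq2-\frac1{B(n-2)}
=2-\frac{1}{0.455n-60.21}\geq2-\frac{3.94}{n}\, .
\end{equation}

Take a unit eigenvector $\xi$ for $E=\lambda_n(q)$ in a nontrivial
irreducible representation $\pi$ of $\SL_n(\Z/q\Z)$. By \eqref{5.3},
$E<2N$. Suppose that all the spaces $V_i$ and $V_i'$ are zero. Then
$\ell=\ell_0$, and the first inequality in \eqref{4.4} gives $W\geq N\ell$.
By \eqref{4.5}, $\ell\leq0.01$. Now \eqref{4.1} and \eqref{5.4} give
$E\geq2n-3.96$, contrary to \eqref{5.3}.

After a conjugation, and after replacing $\pi$ by $\pi\circ\tau$ if
necessary, we therefore have $V_1\neq0$. The group $R_1K_1$ maps onto the
stabilizer of $\epsilon_1$ in $\SL_n(\Z/q\Z)$. By Frobenius reciprocity,
$\pi$ is contained in $\ell^2(\Omega_q)$, and so $\omega_n(q)\leq E$.
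\qed

\bigskip

\end{document}
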